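\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\begin{center}
{\bf\LARGE Bernstein problem for Weingarten\\[2mm] hypersurfaces in higher dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.6cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We settle the higher-dimensional Bernstein problem for elliptic Weingarten hypersurfaces. It asks whether an entire graph in $\R^{n+1}$ whose principal curvatures satisfy an elliptic relation must be a hyperplane. We prove that it must when $n\le 7$, and this range is optimal. We assume no uniform ellipticity, concavity or variational structure, and no bound on the slope or the curvature. We first compare the graph with tangent hemispheres and deduce that its blow-downs minimize area. We then improve its flatness until it is confined to a slab. For $n=2$ the comparison also shows that, for every elliptic relation satisfied by planes, the best constant in the Heinz curvature inequality tends to $\pi^2/2$ as the disk grows.

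\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} Weingarten hypersurface, entire graph, Bernstein theorem, curvature

\vspace*{0.2cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} 53C42, 53A10, 35J60, 35B08}
\end{quote}

\section{Introduction and the main result}

Let $u$ be a $C^2$ function on a domain in $\R^n$, $n\ge2$, and let $\Sigma\subset\R^{n+1}$ be its graph. Put $W=\sqrt{1+|\nabla u|^2}$. The principal curvatures $\kappa_1,\dots,\kappa_n$ of $\Sigma$ are the eigenvalues of the symmetric matrix
\[
A[u]=W^{-1}(I+\nabla u\otimes\nabla u)^{-1/2}\,\nabla^2u\,(I+\nabla u\otimes\nabla u)^{-1/2}.
\]
The graph is a Weingarten hypersurface if they satisfy a relation
\begin{equation}\label{wein}
F(A[u])=0 .
\end{equation}

\begin{definition}\label{def}
A continuous real function $F$ on the symmetric $n\times n$ matrices is an \emph{elliptic Weingarten operator} if
\begin{enumerate}
\item[a)] $F(A)$ depends only on the eigenvalues of $A$;
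\item[b)] $F(A+P)\ge F(A)$ whenever $P\ge0$;
\item[c)] $F$ is of class $C^2$ near $0$, and its differential at $0$ does not vanish.
\end{enumerate}
\end{definition}

Examples are $\sum\kappa_i$, $\sum(\kappa_i+\kappa_i^3)$ and $\sum\arctan\kappa_i$. For $n=2$ the definition includes all the classical elliptic relations $H=g(H^2-K)$ between the mean and Gaussian curvatures, where $g\in C^2([0,\infty))$ and $4tg'(t)^2<1$.

When $F=\tr$, equation \eqref{wein} is the minimal surface equation. By the work of Bernstein, Fleming, De Giorgi, Almgren and Simons, its entire solutions are affine for $n\le7$; see the monograph of E. Giusti \cite{GIUSTI}. E. Bombieri, E. De Giorgi and E. Giusti \cite{BDG} showed that this fails for $n\ge8$. For $n=2$, E. Heinz \cite{HEINZ} gave the quantitative form
\begin{equation}\label{heinz}
|K(\xi)|\le c_0/R^2,
\end{equation}
where $\xi$ is the point above the center of a minimal graph over a disk of radius $R$. The best constant is $c_0=\pi^2/2$. This was proved by R. Finn and R. Osserman \cite{FO} for a horizontal tangent plane, and by D. Kalaj and P. Melentijevi\'c \cite{KM} in general. See also \cite{KZ} for a refinement.

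It is natural to ask whether this rigidity is special to the mean curvature.

\begin{problem}[Bernstein problem]\label{prob}
Let $F$ be an elliptic Weingarten operator and $n\le7$. Is every solution of \eqref{wein} on $\R^n$ affine?
\end{problem}

For surfaces the question goes back to H. Rosenberg and R. Sa Earp \cite{RS}; see \cite{FGM}. The uniformly elliptic case follows from a theorem of L. Simon \cite{SIMON1}. I. Fern\'andez, J. A. G\'alvez and P. Mira \cite{FGM} treated surfaces of bounded curvature and a class of non-uniformly elliptic relations, and their work was extended in \cite{BGLZ}. These results rest on the quasiconformality of the Gauss map, which is a two-dimensional tool.

In higher dimensions, Bernstein's theorem has been extended to parametric variational problems. Simon \cite{SIMON2} proved it for $n=3$, and for $n\le7$ when the functional is close to area. C. Mooney and Y. Yang \cite{MY} found counterexamples for general functionals when $n\ge4$. A Weingarten equation is usually not variational, so it comes with no area bound, monotonicity formula or stability inequality. For $3\le n\le7$ we know of no earlier answer to Problem~\ref{prob}, even for uniformly elliptic $F$. These dimensions are our main concern, although the proof applies equally to $n=2$.

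\begin{theorem}\label{main}
Let $F$ be an elliptic Weingarten operator and let $u\in C^2(\R^n)$ solve \eqref{wein}. If $n\le7$, then $u$ is affine. If $n\ge8$, the same is true provided that $|u(x)|\le C(1+|x|)$ for some $C$.
\end{theorem}

By \cite{BDG}, the first assertion does not extend to $n=8$.

Our argument bears some resemblance to the comparison method of \cite{FO} and \cite{KM}. There a graph is compared with a Scherk type surface that has the same normal at a given point. Since the model becomes vertical at the boundary of its domain, the comparison needs no information about the boundary values of the graph. Our models are hemispheres, which share this feature. Rather than a count of nodal sectors, which works only in the plane, we use a count of tangencies averaged over all positions of the model.

The averaged count is a measure estimate of Alexandrov--Bakelman--Pucci type, in the sliding form used by X. Cabr\'e \cite{CABRE} and O. Savin \cite{SAVIN1,SAVIN2}. The point here is that its constant tends to $1$ for large hemispheres, uniformly in the slope. This turns out to replace the missing variational structure.

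Denote by $E^-=\{z\le u(x)\}$ and $E^+=\{z\ge u(x)\}$ the two closed sides of $\Sigma$.

\begin{theorem}\label{blow}
Let $n\ge2$, $F(0)=0$, and let $u\in C^2(\R^n)$ solve \eqref{wein}. Let $X_k\in\Sigma$ and $R_k\to\infty$. Along a subsequence, the sets $(E^\pm-X_k)/R_k$ converge to closed sets $E^\pm_\infty$, locally in the Hausdorff sense and in $L^1_{\rm loc}$. The limits are complementary up to a null set and locally minimize perimeter. Each has positive measure in every neighborhood of each of its points. If $n\le7$, they are the two closed half-spaces bounded by a hyperplane through $0$.
\end{theorem}

This hyperplane may be vertical, and it may depend on the sequence. The second step removes both difficulties.

\begin{theorem}\label{slab}
Let $n\le7$, $F(0)=0$, and let $u\in C^2(\R^n)$ solve \eqref{wein}. Then $u(x)-p\cdot x$ is bounded for some $p\in\R^n$.
\end{theorem}

In the plane the tangencies can be counted with signs. This gives a local estimate, and shows that the constant found in \cite{KM} governs every elliptic Weingarten equation on large disks.

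\begin{theorem}\label{const}
Let $n=2$ and $F(0)=0$. Let $c_F(R)$ be the supremum of $R^2|K(\xi)|$ over all solutions of \eqref{wein} on a disk of radius $R$, where $\xi$ lies above the center. Then
\[
\lim_{R\to\infty}c_F(R)=\frac{\pi^2}{2}.
\]
\end{theorem}

\subsection{Organization of the paper}
Subsection~\ref{prelim} fixes the notation and states the known results that we use. Theorems~\ref{blow}, \ref{slab} and \ref{const} are proved in Sections~\ref{sec2}, \ref{sec3} and \ref{sec4}, respectively. The first two of them give the main result as follows.

\begin{proof}[Proof of Theorem~\ref{main}]
Lower a ball of radius $r$ until it touches $\Sigma$. At the contact point $A[u]\le I/r$, so $F(I/r)\ge0$. Raising a ball from below gives $F(-I/r)\le0$. Letting $r\to\infty$, we obtain $F(0)=0$.

We claim that there are $p\in\R^n$ and $R_k\to\infty$ with
\[
\sup_{|x|\le R_k}|u(x)-p\cdot x|=o(R_k).
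\]
For $n\le7$ this follows from Theorem~\ref{slab}. If $u$ has linear growth, apply Theorem~\ref{blow} with $X_k=(0,u(0))$. Then $E^-_\infty$ is the subgraph of a function of linear growth, so it is a non-vertical half-space by Proposition~\ref{gmt} c). The Hausdorff convergence gives the claim.

Proposition~\ref{savin} now yields $|\nabla^2u(x)|\le C/R_k$ for $|x|<R_k/2$ and large $k$. Hence $\nabla^2u\equiv0$.
\end{proof}

\subsection{Weingarten graphs and mean curvature}\label{prelim}
We write $D_r(x)$ for open balls in $\R^n$ and $B_r(X)$ for open balls in $\R^{n+1}$, omitting the center when it is $0$. The position vector and the upward unit normal of a graph are
\[
X=(x,u(x)),\qquad N=(\nu,1/W),\qquad \nu=-\nabla u/W .
\]
The matrix $-\nabla\nu$ has eigenvalues $\kappa_i$, so $\tr A[u]=-\dv\nu$.

Equation \eqref{wein} is invariant under rigid motions of the oriented hypersurface. The function $-u$ solves the equation for the operator $-F(-A)$, which also satisfies Definition~\ref{def}. Thus every statement about $E^-$ has a counterpart for $E^+$.

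From now on $F(0)=0$. By Definition~\ref{def}, the differential of $F$ at $0$ is a positive multiple of the trace, and we normalize it to be the trace. The function $u(Rx)/R$ solves the equation for
\[
F_R(A)=R\,F(A/R),
\]
and $F_R\to\tr$ in $C^2$ on bounded sets as $R\to\infty$.

\begin{lemma}\label{small}
There are $t_0>0$ and $\omega:(0,t_0]\to[0,1/2]$, with $\omega(t)\to0$ as $t\to0$, such that the following holds. If $F(A)=0$ and $A\le tI$ with $0<t\le t_0$, then
\[
A\ge-ntI\qquad\text{and}\qquad \tr A\ge-t\,\omega(t).
\]
\end{lemma}

\begin{proof}
Put $\omega(t)=t^{-1}\sup\{|F(B)-\tr B|:\|B\|\le nt\}$, where $\|\cdot\|$ is the operator norm. Choose $t_0$ so that $\omega\le1/2$ on $(0,t_0]$. Let $B\ge A$ be obtained by replacing each eigenvalue $\kappa_i$ of $A$ by $\max(\kappa_i,-nt)$. Then $F(B)\ge0$, so $\tr B\ge-t\omega(t)$. If some $\kappa_i\le-nt$, then $\tr B\le-t$, which is impossible. Hence $B=A$.
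\end{proof}

We shall use the small perturbation theorem of Savin \cite{SAVIN1}. Suppose that $G(M,q)$ is nondecreasing in the symmetric matrix $M$, that $G(0,q)=0$, and that $G$ is uniformly elliptic and of class $C^2$ in a neighborhood of $(0,0)$. Then solutions of $G(\nabla^2w,\nabla w)=0$ in $D_1$ with $|w|\le\eps_0$ satisfy $\|w\|_{C^{2,1/2}(D_{1/2})}\le C$. The constants depend only on $n$, the neighborhood, and the ellipticity constants and $C^2$ norm of $G$ there. These data are uniform for the operators $F_R$, $R\ge1$. Taking $w=u(Rx)/R-p\cdot x$, we obtain the following.

\begin{proposition}\label{savin}
For each $p\in\R^n$ there are $\eps_0,C>0$ with the following property. If $R\ge1$ and $u$ solves \eqref{wein} in $D_R$ with $|u-p\cdot x|\le\eps_0R$, then $u(Rx)/R$ has norm at most $C$ in $C^{2,1/2}(D_{1/2})$.
\end{proposition}

We also need some classical facts on minimal boundaries. In them, sets are identified up to null sets.

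\begin{proposition}[see \cite{GIUSTI}]\label{gmt}
Let $E\subset\R^{n+1}$ locally minimize perimeter, and suppose that $E$ and its complement have positive measure.
\begin{enumerate}
\item[a)] For some $\rho_j\to\infty$, the sets $E/\rho_j$ converge in $L^1_{\rm loc}$ to a perimeter minimizing cone $\mathcal C$ with nonempty boundary. If $\mathcal C$ is a half-space, so is $E$.
\item[b)] If $n\le6$, then $\mathcal C$ is a half-space. If $n=7$, then $\partial\mathcal C\setminus\{0\}$ is smooth.
\item[c)] If $E$ is the subgraph of a function $f$ with $|f(x)|\le C(1+|x|)$, then $f$ agrees almost everywhere with an affine function.
\end{enumerate}
\end{proposition}

\section{Proof of Theorem~\ref{blow}}\label{sec2}

For $v\in C^2(\R^n)$ and $r>0$ put
\begin{equation}\label{env}
v^r(y)=\max_{|x-y|\le r}\Big(v(x)+\sqrt{r^2-|x-y|^2}\Big).
\end{equation}
Thus the lower hemisphere of radius $r$ centered at $(y,v^r(y))$ rests on the graph of $v$. The subgraph of $v^r$ is the closed $r$-neighborhood of the subgraph of $v$.

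\begin{lemma}[Comparison with hemispheres]\label{hemi}
Suppose that $\eps\ge0$ and that $\tr A[v]\ge-\eps/r$ at every point where $A[v]\le I/r$. Then every Borel function $\psi\ge0$ on $\R^{n+1}$ satisfies
\begin{equation}\label{count}
\int_{\R^n}\psi(y,v^r(y))\,dy\le e^{\eps}\int_{\R^n}\psi\big(X(x)+rN(x)\big)\,dx,
\end{equation}
where $X$ and $N$ refer to the graph of $v$. Moreover, $v^r$ is locally semiconvex and $\tr A[v^r]\ge-\eps/r$ almost everywhere.
\end{lemma}

\begin{proof}
The hemisphere is vertical along its rim and $v$ is locally Lipschitz. So every maximum point $x$ in \eqref{env} satisfies $|x-y|<r$. The first and second order conditions at $x$ read
\[
(y,v^r(y))=X(x)+rN(x),\qquad A[v](x)\le I/r .
\]
Let $\Gamma$ be the closed set of all these maximum points, as $y$ ranges over $\R^n$. The $C^1$ map $T(x)=x+r\nu(x)$ sends $\Gamma$ onto $\R^n$. On $\Gamma$ the numbers $1-r\kappa_i$ are nonnegative, so
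\begin{equation}\label{jac}
0\le\det\nabla T=\prod_i(1-r\kappa_i)\le e^{-r\tr A[v]}\le e^\eps .
\end{equation}
The area formula gives \eqref{count}.

For $y$ in a compact set, $|x-y|=r|\nu(x)|$ stays away from $r$. Hence $v^r$ is locally a supremum of functions with uniformly bounded second derivatives, and so it is locally semiconvex. By Alexandrov's theorem it is twice differentiable at almost every $y$. The function $v(\cdot+x-y)+\sqrt{r^2-|x-y|^2}$ touches $v^r$ from below at such a point. Therefore $\tr A[v^r](y)\ge\tr A[v](x)\ge-\eps/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{blow}]
The sets $E_k^\pm=(E^\pm-X_k)/R_k$ are the two sides of the graph of a function $u_k$. Pass to a subsequence along which they converge, locally in the Hausdorff sense, to closed sets $E^\pm_\infty$. The limits cover $\R^{n+1}$ and both contain $0$. For fixed $r$ and large $k$, Lemma~\ref{small} shows that Lemma~\ref{hemi} applies to $u_k$ with
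\[
\eps=\eps_k(r):=\omega\big(1/(rR_k)\big),\qquad \lim_{k\to\infty}\eps_k(r)=0 .
\]

\emph{Step 1. Convergence in measure.}
Let $0\le\phi\in C^1_c(\R^{n+1})$ and put $\psi(x,z)=\int_{-\infty}^z\phi(x,s)\,ds$. This function is Lipschitz and vanishes for large $|x|$. For $r\le1$, inequality \eqref{count} gives
\[
\int_{\{z\le u_k^r\}}\phi\le e^{\eps_k(r)}\Big(\int_{E_k^-}\phi+C_\phi\, r\Big).
\]
For large $k$ the set $\{z\le u_k^r\}$ contains $E^-_\infty\cap\spt\phi$. Letting $k\to\infty$ and then $r\to0$, we find
\[
\int_{E^-_\infty}\phi\le\liminf_{k\to\infty}\int_{E_k^-}\phi .
\]
On the other hand, $\limsup\mathbf 1_{E_k^-}\le\mathbf 1_{E_\infty^-}$ pointwise. Hence $E_k^-\to E^-_\infty$ in $L^1_{\rm loc}$. The same holds for $E_k^+$, and therefore $E^-_\infty\cap E^+_\infty$ is a null set.

\emph{Step 2. Density.}
Let $Y\in E^-_\infty$ and choose $Y_k=(a_k,b_k)\in E_k^-$ tending to $Y$. Then $u_k^r\ge u_k(a_k)\ge b_k$ on $D_r(a_k)$. Apply \eqref{count} to the indicator function of $D_r(a_k)\times[b_k,\infty)$. Since $e^{1/2}<2$, we get
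\[
|D_r|\le2\,\big|\{x\in D_{2r}(a_k):u_k(x)\ge b_k-r\}\big| .
\]
The product of the last set with $(b_k-2r,b_k-r)$ lies in $E_k^-\cap B_{3r}(Y_k)$. By Step 1, $|E_\infty^-\cap B_{3r}(Y)|\ge r|D_r|/2$ for every $r>0$. The same holds for $E^+_\infty$.

\emph{Step 3. Minimality.}
Choose $r_k\to0$ so slowly that $\eps_k(r_k)/r_k\to0$. The subgraphs of $u_k^{r_k}$ contain $E_k^-$ and have the same Hausdorff limit. So they also converge to $E_\infty^-$ in $L^1_{\rm loc}$.

The mollifications of a semiconvex function have locally bounded gradients, and their Hessians are locally bounded below. Both converge almost everywhere to those of the function. By Lemma~\ref{hemi} and dominated convergence, we can therefore choose smooth functions $w_k$ whose subgraphs $G_k$ tend to $E_\infty^-$ in $L^1_{\rm loc}$, while the negative part of $\tr A[w_k]$ tends to $0$ in $L^1_{\rm loc}$. Let $Z_k$ be the upward unit normal of the graph of $w_k$, extended to be independent of $z$. Then $\dv Z_k=-\tr A[w_k]$.

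For $0\le\phi\in C^1_c(\R^{n+1})$ and a set $G$ of locally finite perimeter, write $P_\phi(G)=\int\phi\,d|\nabla\mathbf 1_G|$. The divergence theorem gives
\[
P_\phi(G_k)=\int_{G_k}\dv(\phi Z_k),\qquad P_\phi(G_k\cap G)\ge\int_{G_k\cap G}\dv(\phi Z_k).
\]
Since $P_\phi(G_k\cup G)+P_\phi(G_k\cap G)\le P_\phi(G_k)+P_\phi(G)$, it follows that
\[
P_\phi(G_k\cup G)\le P_\phi(G)+\int_{G_k\setminus G}|\nabla\phi|+o(1).
\]
By lower semicontinuity, and by the same argument for $E^+_\infty$,
\begin{equation}\label{onesided}
P_\phi(E_\infty^\pm\cup G)\le P_\phi(G)+\int_{E_\infty^\pm\setminus G}|\nabla\phi| .
\end{equation}
Taking $G=\emptyset$ shows that $E_\infty^\pm$ have locally finite perimeter.

Now let $G$ agree with $E^-_\infty$ outside a ball, and let $\phi=1$ on that ball. Let $G'\subset E^+_\infty$ be the complement of $E^-_\infty\cup G$. Apply \eqref{onesided} to the pairs $(E^+_\infty,G')$ and $(E_\infty^-,G)$. Both integral terms vanish, so
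\[
P_\phi(E^-_\infty)=P_\phi(E^+_\infty)\le P_\phi(G')=P_\phi(E^-_\infty\cup G)\le P_\phi(G).
\]
Thus $E^-_\infty$ locally minimizes perimeter, and so does $E^+_\infty$.

\emph{Step 4. The case $n\le7$.}
By Step 2, Proposition~\ref{gmt} applies to $E^-_\infty$. Its cone $\mathcal C$ is a half-space if $n\le6$. For $n=7$ we follow De Giorgi's argument. The cone is mapped into itself by downward translations, so its outer normal satisfies $N_8\ge0$. The link of $\partial\mathcal C$ is a closed embedded minimal hypersurface of $S^7$, which is connected by Frankel's theorem. On the link
\[
\Delta N_8=-\Big(\sum\kappa_i^2\Big)N_8\le0,
\]
so $N_8$ is constant. If it is positive, then $\partial\mathcal C$ is flat. If it is zero, then $\mathcal C$ is invariant under vertical translations, and so the origin is a regular point. In both cases $\mathcal C$ is a half-space.

Hence $E^\pm_\infty$ agree with complementary half-spaces up to null sets. They are closed, so by Step 2 they are exactly the closed half-spaces. Both contain $0$.
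\end{proof}

\section{Width of an entire graph and the proof of Theorem~\ref{slab}}\label{sec3}

Throughout this section $n\le7$ and $0\in\Sigma$. Let $h(R)$ be the least $h\ge0$ for which there is a unit vector $e$ with
\begin{equation}\label{width}
Y\cdot e\le h\ \text{ on } E^-\cap\overline B_R,\qquad Y\cdot e\ge-h\ \text{ on } E^+\cap\overline B_R .
\end{equation}
The function $h$ is nondecreasing and $h(R)\le R$. By Theorem~\ref{blow}, $h(R)=o(R)$.

The next lemma is an improvement of flatness in the spirit of De Giorgi and of \cite{SAVIN2}. The hypersurface need not be a graph in the direction $e$, and we have no bound for its area. Theorem~\ref{blow}, applied at the scale $h(R)$, takes the place of such a bound.

\begin{lemma}\label{improve}
There are $\theta\in(0,1)$ and $L>0$ such that $h(R)\ge L$ implies $h(\theta R)\le\frac\theta2h(R)$.
\end{lemma}

\begin{proof}
The number $\theta=\theta(n)\le1/4$ will be fixed at the end. If no $L$ works, there are $R_k$ with
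\[
h_k:=h(R_k)\to\infty,\qquad h(\theta R_k)>\tfrac\theta2h_k .
\]
Then $R_k\to\infty$ and $\eps_k:=h_k/R_k\to0$. Rescale by $1/R_k$, and rotate so that the vector $e$ in \eqref{width} becomes the last coordinate vector. Call the resulting sets $E_k^\pm$ and $\Sigma_k$, and the new coordinates $(x,s)$. For $|x|\le1/2$ put
\begin{align*}
a_k(x)&=\eps_k^{-1}\max\{s\in[-\tfrac12,\tfrac12]:(x,s)\in E_k^-\},\\
b_k(x)&=\eps_k^{-1}\min\{s\in[-\tfrac12,\tfrac12]:(x,s)\in E_k^+\}.
\end{align*}
The function $a_k$ is upper semicontinuous and $b_k$ is lower semicontinuous. The points $(x,\eps_ka_k(x))$ and $(x,\eps_kb_k(x))$ lie on $\Sigma_k$, and
\[
-1\le b_k\le a_k\le1,\qquad b_k(0)\le0\le a_k(0).
\]
Along a subsequence, the subgraphs of $a_k$ and the epigraphs of $b_k$ converge in the Hausdorff sense to those of semicontinuous functions $a\ge b$. In particular, $\limsup a_k(x_k)\le a(x)$ whenever $x_k\to x$, and $a_k(x_k)\to a(x)$ for some such sequence.

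\emph{Step 1. In $D_{1/2}$, $a$ is subharmonic and $b$ is superharmonic.}
Let $P$ be a quadratic polynomial such that $a-P$ has a strict local maximum at $x\in D_{1/2}$. Then $a_k-P$ has a local maximum at points $x_k\to x$. So a vertical translate of the graph of $\eps_kP$ touches $E_k^-$ from outside. At the contact point, the second fundamental form of $\Sigma_k$ is at most that of this graph, which is $\eps_k(\nabla^2P+o(1))$. By Lemma~\ref{small} with $t=C\eps_k/R_k$, its trace is at least $-o(\eps_k)$. Thus $\Delta P\ge0$. Hence $a$ is subharmonic in the viscosity sense, and therefore in the usual sense. The argument for $b$ is symmetric.

\emph{Step 2. We have $a=b$ almost everywhere.}
Fix $0\le\phi\in C^1_c(D_{1/2})$. Take $\tau>0$ with $2\sqrt\tau<\operatorname{dist}(\spt\phi,\partial D_{1/2})$, and put $r_k=\tau/\eps_k$. For $y\in\spt\phi$, maximize
\[
\eps_ka_k(x)+\sqrt{r_k^2-|x-y|^2}\qquad\text{over }|x|\le1/2 .
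\]
Since $d^2/(2r)\le r-\sqrt{r^2-d^2}\le d^2/r$ for $0\le d\le r$, each maximum point $x$ satisfies
\begin{equation}\label{contact}
|x-y|\le2\sqrt\tau,\qquad a_k(x)\ge\tilde a_k(y):=\max_{|x'|\le1/2}\Big(a_k(x')-\frac{|x'-y|^2}{\tau}\Big).
\end{equation}
Let $\Gamma_k$ be the set of all these maximum points. The maximum value is continuous in $y$, so $\Gamma_k$ is compact and $a_k$ is continuous on it.

Above each $x\in\Gamma_k$, a hemisphere of radius $r_k$ touches $\Sigma_k$ at $(x,\eps_ka_k(x))$. Near that point $\Sigma_k$ is a $C^2$ graph, and $y=T_k(x):=x+r_k\nu$. Thus $T_k$ maps $\Gamma_k$ onto $\spt\phi$ and is locally the restriction of a $C^1$ map. By Lemma~\ref{small} and \eqref{jac}, its Jacobian lies between $0$ and $1+o(1)$.

\begin{claim}\label{thin}
$\sup_{\Gamma_k}(a_k-b_k)\to0$ as $k\to\infty$.
\end{claim}

\begin{proof}
Suppose that $a_k(x_k)-b_k(x_k)\to d>0$ along a subsequence, with $x_k\in\Gamma_k$. Move $(x_k,\eps_ka_k(x_k))$ to the origin and dilate by $1/\eps_k$. Up to a rotation, this rescales the original graph by $1/h_k$ about one of its points. Since $h_k\to\infty$, Theorem~\ref{blow} shows that the two sides subconverge to complementary closed half-spaces with $0$ on their boundary.

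The touching hemispheres converge to the hyperplane $\{s=0\}$, because their radii tend to infinity and $|\nu|\le2\sqrt\tau/r_k\to0$. The points $x_k$ stay away from $\partial D_{1/2}$, so on any fixed ball the dilated sets $E_k^-$ eventually lie below these hemispheres. Their limit is therefore $\{s\le0\}$, and the limit of the dilated sets $E_k^+$ is $\{s\ge0\}$. But the latter contains $(0,-d)$, a contradiction.
\end{proof}

The area formula, \eqref{contact} and Claim~\ref{thin} give
\begin{align*}
\int\phi\,(1+\tilde a_k)\,dy&\le(1+o(1))\int_{\Gamma_k}\phi(T_kx)\,(1+a_k(x))\,dx\\
&\le\int\phi\,(1+b_k)\,dx+C_\phi\sqrt\tau+o(1).
\end{align*}
We have $\tilde a_k\ge-1$ and $\liminf\tilde a_k\ge a$. Applying Fatou's lemma and letting $\tau\to0$, we get $\int\phi a\le\liminf\int\phi b_k$. Symmetrically, $\int\phi b\ge\limsup\int\phi a_k$. Since $b_k\le a_k$, this gives $\int\phi a\le\int\phi b$. As $a\ge b$, Step 2 is proved.

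\emph{Step 3. Conclusion.}
The averages of $a$ and $b$ over a small ball about $x$ agree. By Step 1 they lie above $a(x)$ and below $b(x)$. So $a=b$ everywhere in $D_{1/2}$, and this function is harmonic. Consequently $a_k$ and $b_k$ converge to it locally uniformly, $|a|\le1$, and $a(0)=0$.

Put $q=\nabla a(0)$. Then $|a(x)-q\cdot x|\le C_n\theta^2$ for $|x|\le\theta$. For large $k$ it follows that
\[
s-\eps_kq\cdot x\le2C_n\theta^2\eps_k\ \text{ on }E_k^-\cap\overline B_\theta,\qquad
s-\eps_kq\cdot x\ge-2C_n\theta^2\eps_k\ \text{ on }E_k^+\cap\overline B_\theta .
\]
The vector $(-\eps_kq,1)$ has length at least $1$, so $h(\theta R_k)\le2C_n\theta^2h_k$. This is a contradiction once $4C_n\theta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slab}]
Lemma~\ref{improve} and monotonicity give $h(R)\le\max\{L,\frac\theta2h(R/\theta)\}$. Iterating,
\[
h(R)\le\max\{L,(\theta/2)^jh(\theta^{-j}R)\}\le\max\{L,2^{-j}R\}
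\]
for every $j$. Hence $h\le L$. Taking a limit of the vectors in \eqref{width} as $R\to\infty$, we find a unit vector $e$ with $|Y\cdot e|\le L$ on $\Sigma$. Since $\Sigma$ projects onto all of $\R^n$, the vector $e$ is not horizontal. So $u$ differs from a linear function by a bounded one.
\end{proof}

\section{Curvature over large disks and the proof of Theorem~\ref{const}}\label{sec4}

In this section $n=2$, $\xi=0$ and $M=\|A[u]\|$. Choose $t_0$ so that Lemma~\ref{small} holds for both $F(A)$ and $-F(-A)$, and put $\mu=1/t_0$. Letting $t\to0$ in that lemma shows that $A[u]$ is either zero or indefinite. If $m=\min|\kappa_i|\le t_0$, the lemma gives $M\le2m$. Otherwise $M=|K|/m\le\mu|K|$. Therefore
\begin{equation}\label{pinch}
K\le0,\qquad|\tr A[u]|\le M\le\sqrt{2|K|}+\mu|K| .
\end{equation}

\begin{lemma}\label{total}
There is an absolute constant $C$ such that, if $\rho\ge4\mu$ and $u$ solves \eqref{wein} in $D_{6\rho}$, then
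\[
\int_{\Sigma\cap B_\rho}|K|\,d\sigma\le C,\qquad\sigma(\Sigma\cap B_\rho)\le C\rho^2 ,
\]
where $d\sigma=W\,dx$ is the area element.
\end{lemma}

\begin{proof}
After rescaling, $\rho=1$ and \eqref{pinch} holds with $\mu\le1/4$. The preimages of $y$ under $T(x)=x+\nu(x)$ are the points where the graph is tangent to a unit lower hemisphere centered on the vertical line through $y$. Since $|\nu|<1$, the homotopy $x+t\nu$ shows that their signed count, the degree of $T$, equals $1$ for $y\in D_5$. By \eqref{pinch},
\[
\det\nabla T=1-\tr A[u]+K\le3-\tfrac12|K| .
\]
Take $\phi\in C_c(D_5)$ with $0\le\phi\le1$ and $\phi=1$ on $D_4$. Then $\int\phi(T)\det\nabla T\,dx=\int\phi\ge0$. Hence $\int_{D_3}|K|\,dx\le6|D_6|$, and so $\int_{D_3}M\,dx\le C$.

Next we use the exactness of the area form of a hemisphere, as in \cite{SIMON1}. The form $\beta=W^{-1}(\nu_1d\nu_2-\nu_2d\nu_1)$ satisfies $|\beta|\le M$. Since $W^{-2}=1-|\nu|^2$ and $d\nu_1\wedge d\nu_2=K\,dx$, we have, in the sense of distributions,
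\[
d\beta=(W-3/W)\,|K|\,dx .
\]
Let $\eta\in C^1_c(D_3)$ be a fixed cutoff function equal to $1$ on $D_1$. Then
\[
\int\eta|K|W\,dx\le3\int\eta|K|\,dx+\int|\nabla\eta|M\,dx\le C .
\]

Finally, let $\chi(t)=\max(-1,\min(1,t))$. Testing $\dv(\nabla u/W)=\tr A[u]$ with $\eta\chi(u)$ gives
\[
\int_{\{|u|<1\}}\eta\,\frac{|\nabla u|^2}{W}\,dx\le\int(|\nabla\eta|+\eta M)\,dx\le C .
\]
The area bound follows, because $W\le1+|\nabla u|^2/W$.
\end{proof}

\begin{lemma}\label{local}
There are $R_0,\theta_0,C>0$, depending only on $F$, with the following property. If $R\ge R_0$ and $u$ solves \eqref{wein} in $D_R$, then a neighborhood of $0$ in $\Sigma/R$ is a graph over the disk of radius $\theta_0$ in its tangent plane, with $C^{2,1/2}$ norm at most $C$. In particular, $M(0)\le C/R$.
\end{lemma}

\begin{proof}
We use the Courant--Lebesgue argument. Let $\eps=\frac12\min(1,\eps_0)$, where $\eps_0$ is given by Proposition~\ref{savin} for $p=0$. Put $\theta=e^{-j}/6$ for a large integer $j$, and assume that $\theta R\ge\max(4\mu,2)$.

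Let $\Sigma'=\Sigma\cap\{\theta R<|X|<R/6\}$. Lemma~\ref{total} gives $\int_{\Sigma'}|X|^{-2}d\sigma\le Cj$. By \eqref{pinch} and the Cauchy--Schwarz inequality, $\int_{\Sigma'}M|X|^{-1}d\sigma\le C\sqrt j$. The coarea formula and Sard's theorem then provide a regular value $\rho\in(\theta R,R/6)$ of $|X|$ with
\[
\int_{\Sigma\cap\partial B_\rho}M\,ds\le C/\sqrt j .
\]
Fix $j$ so that the right side is at most $\eps/2$. Let $\gamma$ be the outer boundary curve of the component of $\{x:|X(x)|<\rho\}$ containing $0$, and let $U$ be the interior of $\gamma$. Then $N(\gamma)$ lies in a closed spherical cap $Z$ of radius $\eps/2$, centered in the upper hemisphere.

We claim that $N(U)\subset Z$. The complement of $Z$ is connected and contains the south pole, which $N$ omits. So $N|_U$ has degree zero at every point outside $Z$. Its Jacobian has the sign of $K\le0$. If $K$ were nonzero somewhere in $V=\{x\in U:N(x)\notin Z\}$, then $N$ would attain a regular value outside $Z$, and the degree there would be negative. Hence $K=0$ in $V$. By \eqref{pinch}, $N$ is constant on each component of $V$. Since $N(\partial V)\subset Z$, the set $V$ is empty.

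Thus $|N-N(0)|\le\eps$ on the component of $\Sigma\cap B_{\theta R}$ containing $0$. Lifting radial segments from the tangent plane, we see that this component contains a graph over the disk of radius $\theta R/2$ in that plane, with slope at most $2\eps\le\eps_0$. Proposition~\ref{savin} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{const}]
We use the theorem of Kalaj and Melentijevi\'c \cite{KM}: a minimal graph over $D_\rho$ satisfies $|K(\xi)|<\pi^2/(2\rho^2)$, and the constant is sharp.

\emph{The upper bound.}
Let $R_k\to\infty$, and let $u_k$ solve $F_{R_k}(A[u_k])=0$ in $D_1$ with $u_k(0)=0$. By Lemma~\ref{local}, after passing to a subsequence, neighborhoods of $0$ in these graphs converge in $C^2$ to a surface $S$ with $N_3\ge0$. We must show that $|K_S(0)|\le\pi^2/2$, and we may assume that $K_S(0)\ne0$. The Gauss map of $S$ is then open near $0$, so $N_3(0)>0$. Hence $u_k\to u_\infty$ in $C^2$ on a small disk about $0$.

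Fix $\rho<1$. By Lemma~\ref{local}, $A[u_k]$ is bounded on $\overline D_\rho$, so $\tr A[u_k]\to0$ uniformly there. Solve the Dirichlet problem for the minimal surface equation in $D_\rho$ with boundary values $u_k$, and subtract a constant. This gives a solution $v_k\in C^2(D_\rho)\cap C(\overline D_\rho)$ with $v_k(0)=0$, such that $u_k-v_k$ equals a constant $c_k$ on $\partial D_\rho$. Test the difference of the two mean curvature equations with $\chi(u_k-v_k)-\chi(c_k)$, and use the identity
\[
\Big(\frac{\nabla u}{W_u}-\frac{\nabla v}{W_v}\Big)\cdot(\nabla u-\nabla v)=\frac{W_u+W_v}{2}\,|N_u-N_v|^2 .
\]
We obtain
\begin{equation}\label{normals}
\int_{\{|u_k-v_k|<1\}}|N_{u_k}-N_{v_k}|^2\,W_{v_k}\,dx\le4\int_{D_\rho}|\tr A[u_k]|\,dx\to0 .
\end{equation}

Lemma~\ref{local} applies to the minimal surface equation at every scale. So neighborhoods of $0$ in the graphs of $v_k$ subconverge in $C^2$ to a surface $S'$. By \eqref{normals}, the normal of $S'$ at a point $(x,z)$ near $0$ is $N_{u_\infty}(x)$. Hence $S'=S$ near $0$, and \cite{KM} gives
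\[
|K_S(0)|=\lim_{k\to\infty}|K_{v_k}(0)|\le\frac{\pi^2}{2\rho^2}.
\]
Letting $\rho\to1$, we get $\limsup_{R\to\infty}c_F(R)\le\pi^2/2$.

\emph{The lower bound.}
Let $\delta>0$. By sharpness and a slight dilation, there is a minimal graph $v$ over a neighborhood of $\overline D_1$ with $|K_v(0)|>\pi^2/2-\delta$. Consider the functions $w\in C^{2,1/2}(\overline D_1)$ that equal $v$ on $\partial D_1$. The linearization of $\mathcal M(w)=\tr A[w]$ at $v$ is elliptic and has no zeroth order term. By Schauder theory and the inverse function theorem, $\mathcal M$ has a Lipschitz local inverse near $0\in C^{1/2}(\overline D_1)$, with $\mathcal M^{-1}(0)=v$.

The functions $Q_R=F_R-\tr$ tend to $0$ in $C^2$ on bounded sets. So on the unit ball about $v$, the map $w\mapsto Q_R(A[w])\in C^{1/2}(\overline D_1)$ has supremum norm and Lipschitz constant tending to $0$. For large $R$, the map $w\mapsto\mathcal M^{-1}(-Q_R(A[w]))$ is therefore a contraction of that ball, and its fixed point $w_R$ tends to $v$. The function $Rw_R(x/R)$ solves \eqref{wein} in $D_R$. Hence $\liminf_{R\to\infty}c_F(R)\ge\pi^2/2-\delta$, which finishes the proof.
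\end{proof}

\end{document}
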